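\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Zset}{\mathbb Z}
\newcommand{\Qset}{\mathbb Q}
\newcommand{\Rset}{\mathbb R}
\newcommand{\Cset}{\mathbb C}
\newcommand{\Sset}{\mathbb S}
\newcommand{\Bset}{\mathbb B}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\lie}{\mathfrak g}
\newcommand{\step}[1]{\medbreak\noindent\textbf{#1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\title[Weak approximation and rational hyperbolicity]
{Obstructions to the weak approximation of Sobolev maps
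into rationally hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a closed simply connected manifold with infinitely many infinite
homotopy groups. If $N$ is scalable, or coformal, or of dimension at most six,
we construct for infinitely many integers $p$ and for every $m>p$ a map in
$W^{1,p}(\Bset^m;N)$ which is not a weak limit of smooth maps into $N$. For a
simply connected four-manifold with $b_2\ge3$ this happens for every $p\ge3$.
The maps are obtained by radial extensions along a Sierpi\'nski carpet. The
exponents are located by means of the homotopy Lie algebra of $N$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Singularities of Sobolev maps}
Let $N\subset\Rset^\nu$ be a closed simply connected manifold. Point
singularities give a way around the topology of $N$: any map from the boundary
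of a ball into $N$ can be extended radially. Petrache and Van Schaftingen
\cite{PVS} used this to extend every critical trace map with a weak-type bound
that depends only on its energy (see also \cite{BVS}). We study the opposite
operation, which is to remove singularities while keeping the energy under
control.

This is the \emph{weak approximation problem}: is every map in
$W^{1,p}(\Bset^m;N)$ the almost everywhere limit of a sequence of smooth maps
into $N$ which is bounded in $W^{1,p}$? When $p<m$ is not an integer, this holds
if and only if $\pi_{\lfloor p\rfloor}(N)$ is trivial \cite{Bethuel1991}. For
integers $p$ it was conjectured to hold for all targets
\cite[conjecture 7.1]{HangLinII}, and it does hold when $N$ is
$(p-1)$--connected \cite{Hajlasz}. Bethuel disproved the conjecture for
$N=\Sset^2$ and $p=3$ \cite{Bethuel2020}. Detaille and Van Schaftingen
\cite{DVS} did so for $N=\Sset^{2n}$ and $p=4n-1$, and, for each $p\ge2$, for a
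target with infinite fundamental group that depends on $p$. For $m=p+1$, the
approximable maps are described in terms of their singularities in \cite{CO}.

Each of these counterexamples concerns one exponent for a given target. They
rely on a periodic array of singularities, and on the fact that the least
energy of a homotopy class grows like the power $p/(p+1)$ of its charge. For
the classes of high degree of a fixed simply connected target this power is
smaller, and a periodic array can then be removed at a linear cost. This
leaves open whether the failure is confined to a few low exponents.

\subsection{Obstructed exponents}
We call an integer $p$ \emph{obstructed} for $N$ if for every $m>p$ there is a
map in $W^{1,p}(\Bset^m;N)$, constant near $\partial\Bset^m$, which is not the
almost everywhere limit of a bounded sequence of smooth maps into $N$. Weak
approximation then fails on every compact domain manifold of dimension larger
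than $p$.

The manifold $N$ is \emph{rationally hyperbolic} if infinitely many of its
homotopy groups are infinite, and \emph{rationally elliptic} otherwise
\cite{FHT}. Our main result connects this dichotomy with weak approximation.

\begin{theorem}
\label{theoremMain}
Let $N$ be a closed, simply connected, rationally hyperbolic manifold. Assume
that one of the following conditions holds:
\begin{enumerate}[(i)]
\item\label{itemScalable} $N$ is scalable;
\item\label{itemCoformal} $N$ is coformal;
\item\label{itemSix} $\dim N\le6$.
\end{enumerate}
Then infinitely many integers $p$ are obstructed for $N$.
\end{theorem}

Formality and coformality are recalled in \S\ref{sectionWeights}. A manifold is
\emph{scalable}, in the sense of Berdnikov and Manin \cite[theorem A]{BM}, if it
is formal and if null-homotopic $L$--Lipschitz maps from any fixed finite
complex into it have $C(L+1)$--Lipschitz null-homotopies. Thus, for a formal
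hyperbolic target, a linear control in the Lipschitz extension problem forces
weak approximation to fail infinitely often.

The exponents can often be given explicitly.

\begin{theorem}
\label{theoremBottom}
Let $c\ge2$ and assume that $\pi_j(N)$ is finite for $j<c$. If some iterated
Whitehead product of $\ell\ge2$ elements of $\pi_c(N)$ has infinite order, then
$p=\ell(c-1)+1$ is obstructed for $N$.
\end{theorem}

The results on spheres of \cite{Bethuel2020,DVS} correspond to $\ell=2$. Letting
$\ell$ vary, we solve the weak approximation problem on balls for all exponents
under a condition on the Betti numbers $b_j$ of $N$.

\begin{theorem}
\label{theoremBetti}
Assume that $N$ is formal and that $1-b_2t+b_4t^2\le0$ for some $t\in(0,1)$.
Then every integer $p\ge3$ is obstructed. For real $p\in[1,m)$, weak
approximation holds in $W^{1,p}(\Bset^m;N)$ if and only if $p\le2$.
\end{theorem}

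This covers the simply connected closed manifolds of dimension four with
$b_2\ge3$, such as the K3 surface, of dimension five with $b_2\ge2$, and of
dimension six with $b_2\ge4$.

We do not prove theorem~\ref{theoremMain} for all hyperbolic targets; the
difficulty is explained in remark~\ref{remarkLimits}. For elliptic targets our
obstruction disappears for large $p$, and we do not study whether weak
approximation then holds.

The proofs use homotopy invariants that are bounded by a power $w/p$ of the
energy (\S\ref{sectionWeights}). We start from a Lipschitz map of $k$ variables
and insert in it parallel $k$--dimensional sheets of point singularities. The
cross-sections of the sheets are the holes of a Sierpi\'nski carpet. The energy
stays proportional to the volume, whereas the costs of removing the successive
generations add up. This gives an obstruction in the whole range
\[
 p<w<\frac{kp}{k-1},
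\]
instead of only for $w=p+1$ (\S\ref{sectionCarpet}). Sheets with $k$ small
enough are built from Whitehead products in \S\ref{sectionWhitehead}. For
scalable targets they come from derivations of the minimal model
(\S\ref{sectionScalable}): if there were no suitable derivation, all Whitehead
products of classes of high degree would vanish rationally.

\section{Minimal models and weights}
\label{sectionWeights}

We refer to \cite{Sullivan,FHT} for rational homotopy theory. Let
$(\Lambda V,\dif)$ be the minimal model of $N$ over $\Qset$, and let
$\phi:\Lambda V\to\Omega^*(N)$ be the associated morphism into differential
forms. We write $\abs x$ for the degree of $x$. The generators have degree at
least $2$, the differential of a generator is a sum of products of at least two
generators, and $V^p=\operatorname{Hom}(\pi_p(N),\Qset)$.

The Whitehead product makes the spaces $\lie_j=\pi_{j+1}(N)\otimes\Qset$, up to
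signs, into a graded Lie algebra $\lie$. Its bracket is dual to the quadratic
part of $\dif$ \cite[\S13]{FHT}. We shall use two structure theorems.
\begin{enumerate}[(A)]
\item\label{factGrowth} If $N$ is rationally hyperbolic, then
$\sum_jt^j\dim\lie_j$ diverges for some $t\in(0,1)$ \cite[\S33]{FHT}.
\item\label{factRadical} Every solvable ideal of $\lie$ is finite-dimensional
\cite{FHJLT}, \cite[\S36]{FHT}.
\end{enumerate}

A \emph{weighting} is a homogeneous basis of $V$ together with numbers
$w(x)\ge\abs x$ such that, for each basis element $x$, the monomials of $\dif x$
have total weight at most $w(x)$.

The manifold $N$ is \emph{coformal} if the generators can be chosen so that
$\dif$ is purely quadratic. It is \emph{formal} if there is a quasi-isomorphism
$\chi:\Lambda V\to H^*(N;\Qset)$. In the formal case we always use the bigraded
model of Halperin and Stasheff \cite{HS}. It has a weighting by integers which
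is preserved by $\dif$ and by $\chi$, where $H^j(N;\Qset)$ is given the weight
$j$, and $\chi$ and $\phi$ induce the same map in cohomology.

The next estimate comes from Sullivan's integral formulas. The method is due to
Gromov for Lipschitz maps \cite{Gromov}, and to Hardt and Rivi\`ere for Sobolev
maps \cite{HR}. We give the proof because we need the exact exponent.

\begin{proposition}[Growth of homotopy invariants]
\label{propositionGrowth}
Let $v\in V^p$ be a basis element of weight $w$ in some weighting. There is a
constant $C$ such that, for every Lipschitz map $f:\Sset^p\to N$,
\begin{equation}
\label{eqGrowth}
 \abs{v([f])}^{p/w}\le C\Bigl(1+\int_{\Sset^p}\abs{Df}^p\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
We can assume that $f$ is smooth. Set $E=1+\norm{Df}_{L^p}$. We consider forms
$\xi=\sum_i(t^ia_i+t^i\dif t\wedge b_i)$ on $\Sset^p\times[0,1]$ whose
coefficients $a_i,b_i$ are forms on $\Sset^p$. With
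$I\xi=\sum_it^{i+1}b_i/(i+1)$ we have $\dif I\xi+I\dif\xi=\xi-\xi|_{t=0}$.

We construct by induction on the degree a morphism $\Psi$ from $\Lambda V^{<p}$
to these forms, which vanishes on the generators at $t=0$ and equals $f^*\phi$
at $t=1$. For each basis element $x$, the degree of $\Psi(x)$ in $t$ will be
bounded independently of $f$, and its coefficients of degree $i$ will be bounded
by $CE^{w(x)}$ in $L^{p/i}$.

Let $x$ be a basis element of degree $j\le p$. The form $\xi=\Psi(\dif x)$ is
already defined, and $\dif I\xi=\xi$. By H\"older's inequality, the coefficients
of $I\xi$ are bounded by $CE^{w(x)}$ in $L^{p/j}$. Since $w(x)\ge j$, so is the
closed form
\[
 \eta_x=f^*\phi(x)-(I\xi)|_{t=1}.
\]
If $j<p$, then $1<p/j<p$. Hodge theory on $\Sset^p$ and the Sobolev embedding
give a form $\zeta$ with $\dif\zeta=\eta_x$ and
$\norm{\zeta}_{L^{p/(j-1)}}\le CE^{w(x)}$. We set
$\Psi(x)=I\xi+\dif(t\zeta)$.

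If $j=p$, we set instead $\Psi(x)=I\xi+\eta_x$. This shows that on
$\Lambda V^{\le p}$ the morphism $f^*\phi$ is homotopic to the morphism which
vanishes on $V^{<p}$ and sends $x\in V^p$ to $\eta_x$. Hence
$v([f])=\int_{\Sset^p}\eta_v$ \cite[\S11]{Sullivan}, and
$\abs{v([f])}\le CE^w$.
\end{proof}

\section{Concentration of singularities along sheets}
\label{sectionCarpet}

In this section $k,q\ge2$ are integers, $n=k+q$ and $p=n-1$. Since $N$ is simply
connected, a continuous map from the boundary of a cube of $\Rset^n$ into $N$
defines an element of $\pi_p(N)$. The \emph{$T$--grid} consists of the cubes
$T(z+[0,1]^i)$ with $z\in\Zset^i$, in the relevant dimension $i$.

\subsection{Sheets and flows}

\begin{definition}
\label{definitionSheets}
A homomorphism $v:\pi_p(N)\to\Rset$ has \emph{$k$--dimensional sheets of weight
$w$} if there are an integer $\lambda\ge2$ and constants $T_0,L,c_0>0$ with the
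following property. For each power $R$ of $\lambda$ there is an $L$--Lipschitz
map $g:[0,R]^k\to N$. For each power $T$ of $\lambda$ with $T_0\le T\le R$,
there is moreover a continuous map $f_T$ into $N$, defined on the union of the
boundaries of the cubes
\[
 B=B'\times[0,T]^q,\qquad B'\subset[0,R]^k\text{ in the $T$--grid},
\]
such that
\begin{enumerate}[(a)]
\item $f_T$ is $L$--Lipschitz on each face;
\item $f_T(x,y)=g(x)$ when $y\in\partial[0,T]^q$;
\item $v([f_T|_{\partial B}])\ge c_0T^w$ for each of these cubes $B$.
\end{enumerate}
\end{definition}

It is essential that the same map $g$ serves for all the thicknesses $T$.

\begin{proposition}[Sheets obstruct weak approximation]
\label{propositionCriterion}
If $v$ satisfies \eqref{eqGrowth} and has $k$--dimensional sheets of weight $w$,
and if $p<w<kp/(k-1)$, then $p$ is obstructed for $N$.
\end{proposition}

As in \cite{Bethuel2020}, the energy of an approximating sequence will be
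bounded from below by the cost of a branched transport. We use a discrete
version of this idea. A \emph{flow} on a cubical complex of dimension $n$ is a
real $p$--cochain $\Phi$, so that $\Phi(\partial Q)$ is the flux out of a
cube~$Q$.

\begin{lemma}[From approximations to flows]
\label{lemmaFlow}
Let $v$ satisfy \eqref{eqGrowth} and let $R\ge2$ be an integer. Let
$u\in W^{1,p}([0,R]^n;N)$ be locally Lipschitz outside $\frac12\Zset^n$, and let
$u_i$ be smooth maps into $N$ that converge to $u$ almost everywhere. There are
$\tau\in(0,\frac12)^n$ and a flow $\Phi$ on the decomposition of
$\tau+[0,R-1]^n$ into unit cubes such that
$\Phi(\partial Q)=v([u|_{\partial Q}])$ for each of these cubes $Q$, and
\[
 \sum_\sigma\abs{\Phi(\sigma)}^{p/w}
 \le C\Bigl(R^n+\int_{[0,R]^n}\abs{Du}^p
 +\liminf_{i\to\infty}\int_{[0,R]^n}\abs{Du_i}^p\Bigr).
\]
The sum runs over the $p$--dimensional faces, and $C$ depends only on $N$, $v$
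and $w$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the quantity in parentheses. We can assume that it is
finite, since flows with prescribed fluxes always exist. Let $X$ be the cubical
complex and let $X^j$ be its $j$--skeleton. By Fubini's theorem and Fatou's
lemma, we can choose $\tau$ and a subsequence along which
\[
 \int_{X^p}\bigl(\abs{Du}^p+\abs{Du_i}^p\bigr)
 +\int_{X^{p-1}}\bigl(\abs{Du}^p+\abs{Du_i}^p\bigr)\le C\mathcal E
\]
and $u_i\to u$ almost everywhere on $X^{p-1}$. By Morrey's embedding the
convergence is uniform on $X^{p-1}$. The map $u$ is Lipschitz on $X^p$, because
this set does not meet $\frac12\Zset^n$.

Fix $i$ large. We define $F$ on the $p$--skeleton of $X\times[0,1]$ to be $u_i$
on $X^p\times\{0\}$, to be $u$ on $X^p\times\{1\}$, and to be the nearest point
projection of $(1-t)u_i+tu$ onto $N$ on $X^{p-1}\times[0,1]$. For each oriented
$p$--face $\sigma$, put
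\[
 \Phi(\sigma)=v\bigl([F|_{\partial(\sigma\times[0,1])}]\bigr).
\]
The estimate follows by summing \eqref{eqGrowth} over the faces. The obstruction
cochain of $F$ is a cocycle. Evaluating it on the boundary of $Q\times[0,1]$
gives, after possibly changing the sign of $\Phi$,
\[
 \Phi(\partial Q)=v([u|_{\partial Q}])-v([u_i|_{\partial Q}]).
\]
The last term vanishes because $u_i$ is continuous on $Q$.
\end{proof}

\subsection{Construction of the singular map}

\begin{proof}[Proof of proposition~\ref{propositionCriterion}]
Set $\alpha=p/w$ and $\theta=k\alpha-k+1$. By assumption, $0<\alpha<1$ and
$\theta>0$. Let $K\ge\max(T_0,12n)$ be a power of $\lambda$, and set
\[
 J=\lfloor K^q/2\rfloor,\qquad R=K^{J+2}.
\]
All the constants below are independent of $K$.

\step{Step 1. The carpet.}
We define \emph{holes} in $[0,R]^q$, for the generations $j=J,\dotsc,1$ in this
order. A cube $P\subset[0,R]^q$ of the $K^{j+1}$--grid is \emph{free} if it is
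not contained in a hole of a generation larger than $j$. In each free cube $P$
we choose one cube of the $K^j$--grid as a hole of generation $j$.

The grids are nested, so the holes have disjoint interiors. Each generation
fills a fraction at most $K^{-q}$ of $[0,R]^q$. Hence, for each $j$, at least
half of the cubes $P$ are free.

\step{Step 2. Radial extensions.}
Let $g$ and $f_T$ be given by definition~\ref{definitionSheets}. We set
$u(x,y)=g(x)$ when $y$ is not in the interior of a hole. Over a hole $P^*$ of
side $T=K^j$, we translate $f_T$ to the boundaries of the cubes
$B=B'\times P^*$, and we extend it radially from the centre $z_B$ of each $B$.

The map $u:[0,R]^n\to N$ is locally Lipschitz outside these centres, and
$\abs{Du(z)}\le CT/\abs{z-z_B}$ on $B$. Since $p<n$, the energy in $B$ is at most
$CT^n$, and so
\begin{equation}
\label{eqUpper}
 \int_{[0,R]^n}\abs{Du}^p\le CR^n.
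\end{equation}

\step{Step 3. The cost of one generation.}
Let $u_i$ be smooth maps into $N$ converging to $u$ almost everywhere. Let
$\Phi$ be the flow of lemma~\ref{lemmaFlow}, translated back by $-\tau$. Its flux
out of each unit cube is nonnegative. Its flux out of each cube
$B\subset[0,R-1]^n$ of generation $j$ is at least $c_0K^{jw}$.

Fix $j$. Consider a cube $Z=Z'\times P$ of the $K^{j+1}$--grid such that $P$ is
free and the concentric cube $3Z$ lies in $[0,R-1]^n$. Such cubes form a fraction
at least $\frac12-\frac{3n}K\ge\frac14$ of the cubes of this grid in $[0,R]^n$.
Since $Z$ contains $K^k$ cubes $B$ of generation $j$, the flux out of any union
of unit cubes containing $Z$ is at least
\[
 \mu_j=c_0K^{k+jw}.
\]
For $s=0,\dotsc,K^{j+1}-1$, let $Z_s\subset3Z$ be the cube obtained by moving the
faces of $Z$ outwards by $s$. Then
\[
 \sum_{\sigma\subset\partial Z_s}\min(\abs{\Phi(\sigma)},\mu_j)\ge\mu_j .
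\]
The boundaries $\partial Z_s$ are disjoint, and the cubes $3Z$ have bounded
overlap. Summing over $s$ and $Z$, we obtain
\[
 \sum_\sigma\min(\abs{\Phi(\sigma)},\mu_j)
 \ge c\,\Bigl(\frac R{K^{j+1}}\Bigr)^nK^{j+1}\mu_j .
\]
Since $\mu_j^\alpha=c_0^\alpha K^{k\alpha+jp}$, this gives
\begin{equation}
\label{eqGeneration}
 \sum_\sigma\mu_j^{\alpha-1}\min(\abs{\Phi(\sigma)},\mu_j)
 \ge c\,R^nK^{k\alpha-p}.
\end{equation}

\step{Step 4. Summing over the generations.}
Since $\mu_{j+1}\ge2\mu_j$ and $0<\alpha<1$, we have for each $t\ge0$
\[
 \sum_{j=1}^J\mu_j^{\alpha-1}\min(t,\mu_j)
 =\sum_{\mu_j\le t}\mu_j^\alpha+t\sum_{\mu_j>t}\mu_j^{\alpha-1}\le Ct^\alpha .
\]
We add the inequalities \eqref{eqGeneration} and use $q-p=1-k$ to get
\[
 \sum_\sigma\abs{\Phi(\sigma)}^\alpha\ge cJK^{k\alpha-p}R^n\ge c'K^\theta R^n.
\]
By lemma~\ref{lemmaFlow} and \eqref{eqUpper}, every approximating sequence thus
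satisfies
\begin{equation}
\label{eqLower}
 \liminf_{i\to\infty}\int_{[0,R]^n}\abs{Du_i}^p\ge(cK^\theta-C)R^n.
\end{equation}

\step{Step 5. Gluing.}
We conclude by the uniform boundedness argument of \cite{HangLinIII,MVS}. Let
$m\ge n$. We add $m-n$ variables on which $u$ does not depend, and rescale
$[0,R]^m$ to $Q=[-1,1]^m$. The resulting map $U_K$ has energy at most $CR^p$. By
\eqref{eqLower}, Fubini's theorem and Fatou's lemma, the lower limit of the
energies of any smooth sequence converging to $U_K$ almost everywhere is at least
$(cK^\theta-C)R^p$.

For $a\in\frac12Q$ outside the singular set of $U_K$, we extend $U_K$ to
$2Q\setminus Q$ by composing it with
\[
 \psi_a(z)=a+(2-\abs z_\infty)\bigl(z/\abs z_\infty-a\bigr).
\]
The map $\psi_a$ is uniformly Lipschitz and is injective on the open shell. Its
Jacobian is at least $c\abs{\psi_a-a}^{m-1}$ in absolute value. The added energy
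is therefore at most $C\int_Q\abs{DU_K(z)}^p\abs{z-a}^{1-m}\,\dif z$. By
averaging, this is at most $CR^p$ for some $a$. The extension is constant on
$\partial(2Q)$, and on $3Q\setminus2Q$ we join this constant to a fixed point
$y_0\in N$ along a shortest geodesic. The total energy remains bounded by $CR^p$.

Choose $K_l$ with $cK_l^\theta-C\ge2^l$, let $R_l$ be the corresponding value of
$R$, and define $\varepsilon_l$ by $\varepsilon_l^{m-p}R_l^p=2^{-l}$. Since
$\sum_l\varepsilon_l<\infty$, there are disjoint cubes $z_l+3\varepsilon_lQ$ in a
bounded set. We put a rescaled copy of $U_{K_l}$ on the $l$--th cube, and the
value $y_0$ elsewhere. This map has energy at most $C\sum_l2^{-l}$. For any
approximating sequence, the lower limit of the energies on each of these
infinitely many cubes is at least $1$, so the sequence is unbounded. A dilation
brings the cubes into a compact subset of $\Bset^m$.
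\end{proof}

\section{Sheets from Whitehead products}
\label{sectionWhitehead}

\subsection{Admissible words}
A \emph{word} in classes $a_i\in\pi_{k_i}(N)$ is a product
\[
 \gamma=[a_1,[a_2,\dotsc,[a_{\ell-1},a_\ell]\dotsb]].
\]
Its \emph{weight} is $w=k_1+\dots+k_\ell$, and it lies in $\pi_p(N)$ with
$p=w-\ell+1$. It is \emph{admissible} if $k_1\le k_i$ for every $i$. By the
Jacobi identity, the words in a set of generators span the Lie algebra that they
generate.

For $\ell=2$ and $T=1$, the map in the next proof is a piece of the periodic map
used for spheres in \cite{DVS}.

\begin{proposition}
\label{propositionWord}
Let $\gamma\in\pi_p(N)$ be an admissible word of length $\ell\ge2$ and weight
$w$. If $v(\gamma)\ne0$ for a basis element $v$ of weight $w$ in some weighting,
then $p$ is obstructed.
\end{proposition}

\begin{proof}
Write $k=k_1$ and $\gamma=[a_1,\beta]$ with $\beta\in\pi_q(N)$. We represent
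$a_1$ by a Lipschitz map on $[0,1]^k$ that sends the boundary to the base point,
and we let $g:\Rset^k\to N$ be its periodic extension.

Let $Y=\Sset^{k_2}\vee\dots\vee\Sset^{k_\ell}$. Let $A:Y\to N$ be a Lipschitz map
that represents $a_i$ on $\Sset^{k_i}$. Let $b:[0,1]^q\to Y$ be a Lipschitz map,
sending the boundary to the base point, that represents the word $\beta$ written
in the inclusions of the spheres. For each integer $T\ge1$ there is a based
$CT$--Lipschitz map $\rho_T:Y\to Y$ that maps each $\Sset^{k_i}$ to itself with
degree $T^{k_i}$. The maps
\[
 b_T(y)=A\bigl(\rho_T(b(y/T))\bigr),\qquad y\in[0,T]^q,
\]
are uniformly Lipschitz. By multilinearity, $b_T$ represents $T^{w-k}\beta$.

We set $f_T(x,y)=g(x)$ when $y\in\partial[0,T]^q$, and $f_T(x,y)=b_T(y)$ when
$x\in\partial B'$. Both formulas give the base point where both apply. By the
definition of the Whitehead product,
\[
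 [f_T|_{\partial B}]=\pm[T^ka_1,T^{w-k}\beta]=\pm T^w\gamma,
\]
with a sign that does not depend on $T$ or $B$. So $v$ or $-v$ has
$k$--dimensional sheets of weight $w$. Finally $w>p$, and by admissibility
\[
 kp-(k-1)w=w-k(\ell-1)\ge k>0.
\]
Propositions~\ref{propositionGrowth} and~\ref{propositionCriterion} now apply.
\end{proof}

\begin{proof}[Proof of theorem~\ref{theoremBottom}]
All the generators have degree at least $c$, so
$w(x)=c(\abs x-1)/(c-1)$ satisfies $w(x)\ge\abs x$. A monomial of $\dif x$ with
$r\ge2$ factors has weight $c(\abs x+1-r)/(c-1)\le w(x)$. This is thus a
weighting, for which all of $V^p$ has weight $c\ell$. Some word of length $\ell$
in elements of $\pi_c(N)$ has infinite order, and it is admissible. We conclude
by proposition~\ref{propositionWord}.
\end{proof}

For a graded vector space $G$, let $h_G(t)=\sum_jt^j\dim G_j$. We say that $G$
\emph{grows exponentially} if $h_G(t)=\infty$ for some $t\in(0,1)$. If $G$ is a
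Lie algebra graded in positive degrees, with enveloping algebra $UG$, the
Poincar\'e--Birkhoff--Witt theorem gives
\begin{equation}
\label{eqPBW}
 h_{UG}(t)\le\prod_j(1-t^j)^{-\dim G_j}\le\exp\frac{h_G(t)}{1-t}.
\end{equation}
So $G$ grows exponentially as soon as $UG$ does.

\begin{lemma}[Existence of admissible words]
\label{lemmaWords}
Let $G$ be a graded Lie algebra generated by finitely many homogeneous elements
of positive degrees. If $G$ grows exponentially, then infinitely many admissible
words in the generators are nonzero in $G$.
\end{lemma}

\begin{proof}
Assume that only finitely many are nonzero, and let $F$ be their span. We order
the generators $a_1,\dotsc,a_r$ by increasing degree. Let $G^i$ be the subalgebra
generated by $a_i,\dotsc,a_r$, and let $G^{r+1}=0$.

In a word in $a_i,\dotsc,a_r$ that contains $a_i$, the subword which starts at
the leftmost occurrence of $a_i$ is admissible. Hence
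$G^i\subset G^{i+1}+UG^{i+1}\cdot F$, for the adjoint action, and
\[
 h_{G^i}\le h_{G^{i+1}}+h_F\,h_{UG^{i+1}}.
\]
By \eqref{eqPBW} and descending induction, $h_G=h_{G^1}$ is finite on $(0,1)$.
\end{proof}

\subsection{Coformal targets}

\begin{proof}[Proof of theorem~\ref{theoremMain} \eqref{itemCoformal}]
Let $\Gamma_1=\lie$ and $\Gamma_{\ell+1}=[\lie,\Gamma_\ell]$. Since $\dif$ is
quadratic, the elements of $V$ that vanish on $\Gamma_2$ are cocycles. By
minimality they inject into $H^*(N;\Qset)$. So $\lie/\Gamma_2$ has a finite
basis, which we represent by classes $a_i\in\pi_{k_i}(N)$. They generate the Lie
algebra $G=\bigoplus_\ell\Gamma_\ell/\Gamma_{\ell+1}$, which satisfies
$h_G=h_\lie$. By \eqref{factGrowth} and lemma~\ref{lemmaWords}, there are
admissible words $\gamma$ of arbitrarily large length $\ell$ with
$\gamma\notin\Gamma_{\ell+1}$.

Choose a homogeneous basis of $\lie$ that contains a basis of each $\Gamma_\ell$,
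and take the dual basis of $V$. If $x$ is dual to an element of
$\Gamma_\ell\setminus\Gamma_{\ell+1}$, we set $\ell(x)=\ell$ and
$w(x)=\abs x+\ell-1$. Because $[\Gamma_i,\Gamma_j]\subset\Gamma_{i+j}$, a
monomial $yz$ can occur in $\dif x$ only if $\ell(y)+\ell(z)\le\ell(x)$, and then
$w(y)+w(z)\le w(x)$. So this is a weighting. Each of the words $\gamma$ above is
detected by a basis element $v$ with $\ell(v)=\ell$, whose weight is that of
$\gamma$. We conclude by proposition~\ref{propositionWord}.
\end{proof}

\subsection{Betti numbers and low dimensions}
When $N$ is formal, $\lie$ is the homology of a free graded Lie algebra
$\mathbb L(W)$, with $W_j=H_{j+1}(N;\Qset)$ for $j\ge1$, for a quadratic
differential $\partial$ which is dual to the cup product
\cite{NM}, \cite[\S24]{FHT}. The elements of $W_1$ and $W_2$ are cycles. Sending
$W_{\ge2}$ to zero defines a morphism from $\lie$ to
\[
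 \mathfrak h=\mathbb L(W_1)/(\partial W_3),
\]
which maps the subalgebra generated by $\lie_1$ onto $\mathfrak h$. The algebra
$U\mathfrak h$ has $b_2$ generators and $r=\dim\partial W_3\le b_4$ quadratic
relations. The Golod--Shafarevich inequality \cite{GS} states that
\begin{equation}
\label{eqGS}
 (1-b_2t+rt^2)\,h_{U\mathfrak h}(t)\ge1
 \qquad\text{whenever $t>0$ and $h_{U\mathfrak h}(t)<\infty$.}
\end{equation}

\begin{proof}[Proof of theorem~\ref{theoremBetti}]
By \eqref{eqGS} and \eqref{eqPBW}, $\mathfrak h$ is infinite-dimensional. Being
generated in degree one, it is nonzero in every positive degree.
Theorem~\ref{theoremBottom} applies with $c=2$ and every $\ell\ge2$. Moreover
$\pi_j(N)\ne0$ for all $j\ge2$, so the remaining exponents are covered by the
results of \cite{Bethuel1991,Hajlasz} recalled in the introduction.
\end{proof}

\begin{proof}[Proof of theorem~\ref{theoremMain} \eqref{itemSix}]
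The manifold $N$ is formal \cite{NM}. A formal manifold is elliptic if its
cohomology ring is that of a product of spheres, or is a quotient of an evenly
graded polynomial ring by a regular sequence, that is, a complete intersection
\cite[\S32]{FHT}. Hence $\dim N\ge4$, with $b_2\ge3$ in dimension four and
$b_2\ge2$ in dimension five. Theorem~\ref{theoremBetti} covers these two cases,
so we assume that $\dim N=6$.

We give $\lie$ the weights dual to those of the bigraded model. Let $G$ be the
subalgebra generated by $\pi_2(N)\otimes\Qset$ and by the part of weight $3$ of
$\pi_3(N)\otimes\Qset$. It contains $\lie_1\oplus\lie_2$, because the remaining
part of $\lie_2$ is spanned by brackets. Since the bracket preserves weights,
each nonzero word in these generators is detected by a basis element of its own
weight. By lemma~\ref{lemmaWords} and proposition~\ref{propositionWord}, it is
enough to show that $G$ grows exponentially.

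\step{Case 1: $b_3>0$.}
If $b_3\ge4$, there are two independent classes in $H^3(N;\Qset)$ whose product
vanishes. They define a surjection from $W_2$ onto a plane. Sending the other
generators to zero, we obtain a morphism which vanishes on $\partial W$ and maps
$G$ onto the free Lie algebra on this plane.

If $b_3=2$, then $b_2\ge1$, since $\Sset^3\times\Sset^3$ is elliptic. We map
$W_1$ onto a line $\Qset x$, $W_2$ onto a line $\Qset y$, and the other
generators to zero. As $[y,y]=0$, this maps $G$ onto
$\mathbb L(x,y)/([x,x])$. Its enveloping algebra
$\Qset\langle x,y\rangle/(x^2)$ grows exponentially.

\step{Case 2: $b_3=0$.}
We show that $U\mathfrak h$ grows exponentially. By Poincar\'e duality, its space
of relations is spanned by the partial derivatives of the cubic form
$F\in\operatorname{Sym}^3W_1$ given by the cup product. We have $b_2\ge2$, since
$\Sset^6$, $\Cset P^3$ and $\Sset^2\times\Sset^4$ are elliptic. If $b_2\ge4$, or
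if $b_2=3$ and $r\le2$, we use \eqref{eqGS} with $t=\frac12$.

If $b_2=r=2$, the cohomology ring is an Artinian Gorenstein algebra with two
generators, hence a complete intersection, which is excluded. If $b_2=2$ and
$r\le1$, then $F$ depends on at most one variable, and $U\mathfrak h$ maps onto
$\Qset\langle x,y\rangle/(x^2)$.

There remains the case $b_2=r=3$. The cohomology ring has dimension $8$. It is
generated by three classes of degree two, which satisfy three independent
quadratic relations. These quadrics have a nonzero common complex zero
$x\in W_1\otimes\Cset$, for otherwise they would form a regular sequence and
present the ring. This means that $x^2$ is a directional derivative of $F$. In a
suitable basis $x,y,z$ we then have
\[
 F=ax^3+F_0(y,z)\qquad\text{or}\qquad F=x^2y+F_0(x,z).
\]
Accordingly $U\mathfrak h\otimes\Cset$ maps onto
$\Cset\langle x,y,z\rangle/(x^2,y^2,yz,zy,z^2)$ or, by setting $x=0$, onto
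$\Cset\langle y,z\rangle/(z^2)$. Both algebras grow exponentially.
\end{proof}

\section{Sheets in scalable manifolds}
\label{sectionScalable}

In general the homotopy of $N$ is not generated by ordinary Whitehead products
of classes of low degree. We replace the class $a_1$ by a cohomology class,
which need not be detected by a sphere.

\subsection{Finding the exponents}
In this subsection $N$ is formal and we use the bigraded model. For a basis
element $x$, let $\partial_x$ be the derivation of $\Lambda V$ that takes the
value $1$ on $x$ and $0$ on the other basis elements. The derivations from
$\Lambda V^{\le i}$ to $\Lambda V$ form a free $\Lambda V$--module
$\mathcal D^i$, with basis $(\partial_x)_{\abs x\le i}$. Its differential
$\delta\vartheta=\dif\vartheta-(-1)^{\abs\vartheta}\vartheta\dif$ is triangular:
\begin{equation}
\label{eqDelta}
 \delta\partial_x=\pm\sum_{\abs x<\abs v\le i}(\partial_x\dif v)\,\partial_v .
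\end{equation}
The ideal $\mathcal I=\ker\chi$ is acyclic, since $\chi$ is a surjective
quasi-isomorphism. By induction on the rank, $\mathcal I\mathcal F$ is acyclic
for every free differential module $\mathcal F$ of finite rank with a triangular
differential.

If $\chi(\partial_y\dif v)\ne0$ for basis elements $y$ and $v$, and if $k$ is the
degree of this cohomology class, then
\begin{equation}
\label{eqStep}
 k\ge2,\qquad\abs v=\abs y+k-1,\qquad w(v)=w(y)+k .
\end{equation}
In particular $w(v)>\abs v$, and
\begin{equation}
\label{eqGood}
 (k-1)\,w(v)<k\abs v\quad\Longleftrightarrow\quad k\bigl(w(y)-\abs y\bigr)<w(y).
\end{equation}

\begin{lemma}
\label{lemmaSlope}
If $N$ is formal and rationally hyperbolic, there are basis elements $y$ of
arbitrarily large degree for which some basis element $v$ satisfies
$\chi(\partial_y\dif v)\ne0$ and the inequalities \eqref{eqGood}.
\end{lemma}

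\begin{proof}
Assume that there is no such $y$ of degree at least $q_0$. Define the slope
$s(x)=w(x)/(\abs x-1)$. If $\abs x\ge q_0$ and $\chi(\partial_x\dif v)$ is a
nonzero class of degree $k$, then $s(x)>w(x)/\abs x\ge k/(k-1)$. By
\eqref{eqStep}, it follows that
\begin{equation}
\label{eqSlope}
 s(v)=\frac{w(x)+k}{(\abs x-1)+(k-1)}<s(x).
\end{equation}

We claim that no differential $\dif v_0$ of a basis element contains a monomial
$yz$ with $\abs y,\abs z\ge q_0$. The groups $\pi_j(N)\otimes\Qset$ with
$j\ge q_0$ then form an infinite-dimensional abelian ideal of $\lie$, which
contradicts \eqref{factRadical}.

Suppose that such a monomial occurs, with $s(y)\le s(z)$. Then
\[
 s(v_0)=\frac{w(y)+w(z)}{(\abs y-1)+(\abs z-1)}\ge s(y).
\]
Thus $v_0$ does not belong to the set $S$ of basis elements $v$ with
$\abs y<\abs v\le\abs{v_0}$ and $s(v)<s(y)$.

We work in $\mathcal D=\mathcal D^{\abs{v_0}}$, and let $\mathcal D_x$ be the
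submodule spanned by the $\partial_v$ with $\abs v>\abs x$. By descending
induction on the degree, we construct for each $x\in S\cup\{y\}$ a derivation
$e_x\in\partial_x+\mathcal I\mathcal D_x$ such that $\delta e_x$ lies in the
submodule $\mathcal E_x$ spanned by the $e_v$ with $v\in S$ and $\abs v>\abs x$.

By the induction hypothesis, $\mathcal E_x$ is a differential submodule of
$\mathcal D_x$. The quotient $\mathcal F=\mathcal D_x/\mathcal E_x$ is free on
the $\partial_v$ with $v\notin S$, and its differential is triangular. For
$v\in S$, the image of $\partial_v$ lies in $\mathcal I\mathcal F$. For
$v\notin S$, the coefficient $\partial_x\dif v$ lies in $\mathcal I$, by
\eqref{eqSlope}. In view of \eqref{eqDelta}, the image of $\delta\partial_x$ is a
cycle of the acyclic complex $\mathcal I\mathcal F$. It is therefore the image of
$\delta\zeta$ for some $\zeta\in\mathcal I\mathcal D_x$, and we take
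$e_x=\partial_x-\zeta$.

We now reduce modulo $(\Lambda^{\ge2}V)\mathcal D$, where $\Lambda^{\ge2}V$ is
spanned by the products of at least two generators. By minimality, $\delta$ maps
$\mathcal I\mathcal D$ into this submodule, so
$\delta\partial_y\equiv\delta e_y$. On the other hand,
\[
 \delta e_y=\sum_{v\in S}c_ve_v\equiv\sum_{v\in S}c_v\partial_v,
\]
because the coefficients $c_v$ have positive degree. Comparing the coefficients
of $\partial_{v_0}$, we find that $\partial_y\dif v_0\in\Lambda^{\ge2}V$. So $yz$
does not occur in $\dif v_0$, which proves the claim.
\end{proof}

We fix a smooth triangulation of $N$, with skeleta $N^j$, and write $I=[0,1]$.
Consider a map
\begin{equation}
\label{eqH}
 H:(N\times\partial I^q)\cup(N^{k-1}\times I^q)\to N,\qquad
 H(z,y)=z\quad\text{for }y\in\partial I^q .
\end{equation}
Its obstruction cocycle $\mathfrak o_H$ assigns to each oriented $k$--simplex $e$
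the class of $H|_{\partial(e\times I^q)}$ in $\pi_{k+q-1}(N)$.

\begin{proposition}[A topological sheet]
\label{propositionTopological}
Let $N$ be formal and rationally hyperbolic. For infinitely many $p$ there are
$k,q\ge2$ with $p=k+q-1$, a basis element $v\in V^p$ with
$p<w(v)<kp/(k-1)$, and a Lipschitz map $H$ as in \eqref{eqH} such that the class
of $v\circ\mathfrak o_H$ in $H^k(N;\Qset)$ is nonzero.
\end{proposition}

\begin{proof}
Take $y$ from lemma~\ref{lemmaSlope}, and choose $v$ of least degree with
$\mathfrak a=\chi(\partial_y\dif v)\ne0$. The second inequality in \eqref{eqGood}
persists when $k$ decreases, so it holds for this $v$. Set $q=\abs y$ and
$p=\abs v$.

In $\mathcal D^{p-1}$, the cycle $\delta\partial_y$ belongs to the acyclic
complex $\mathcal I\mathcal D^{p-1}$. So there is
$\vartheta\in\partial_y+\mathcal I\mathcal D^{p-1}$ with $\delta\vartheta=0$. The
cocycle $\vartheta(\dif v)$ represents $\mathfrak a$.

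Let $P\supset N$ be obtained by attaching cells of dimension at least $p+1$ so as
to kill the homotopy groups of degree at least $p$. Its minimal model is
$\Lambda V^{<p}$. We have $H^{p+1}(P,N;\Qset)=V^p$, and the image of $v$ in
$H^{p+1}(P;\Qset)$ is $\pm[\dif v]$.

By \cite[theorem 2.1]{LS}, the group $\pi_q(\operatorname{Map}(N,P))\otimes\Qset$,
based at the inclusion, is the homology of $\mathcal D^{p-1}$ in degree $-q$. A
map $F:N\times\Sset^q\to P$ corresponds to the derivation given by the
coefficient of the fundamental class $[\Sset^q]$ in a model of $F$. A nonzero
multiple of the class of $\vartheta$ is thus realized by a map $F$ that extends
the inclusion of $N$, and $F^*[\dif v]$ is a nonzero multiple of
$\mathfrak a\times[\Sset^q]$.

We view $F$ as a map of pairs $(N\times I^q,N\times\partial I^q)\to(P,N)$. By
cellular approximation, we can assume that it maps $N^{k-1}\times I^q$, which has
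dimension $p$, into $N$. Its restriction $H$ is as in \eqref{eqH}. Under the
isomorphism
\[
 H^{p+1}(N\times I^q,N\times\partial I^q;\Qset)\simeq H^k(N;\Qset),
\]
the class $F^*v$ is represented by $v\circ\mathfrak o_H$. It is nonzero, because
its image in the cohomology of $N\times\Sset^q$ is $\pm F^*[\dif v]$. Finally, a
small perturbation relative to $N\times\partial I^q$ makes $H$ Lipschitz.
\end{proof}

\subsection{A background for all scales}
From now on $N$ is scalable. We use three results of Berdnikov and Manin. Forms
are taken to be flat, that is, bounded with bounded differential, so that they
can be pulled back by Lipschitz maps.
\begin{enumerate}[(S1)]
\item The algebra $H^*(N;\Rset)$ embeds in the exterior algebra of
$\Rset^{\dim N}$ \cite[proposition 3.1]{BM}.
\item There are an integer $\lambda\ge2$ and $C\lambda^j$--Lipschitz maps
$r_j:N\to N$, with $r_0=\mathrm{id}$, such that $r_j^*\phi$ is homotopic to
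$\phi\circ\rho^j$. Here $\rho$ is the automorphism of the bigraded model that
multiplies elements of weight $w$ by $\lambda^w$. Moreover, $r_j$ and
$r_{j-1}\circ r_1$ are joined by a $C\lambda^j$--Lipschitz homotopy
$F_j:N\times I\to N$ \cite[\S8, in particular lemma 8.4]{BM}.
\item (Shadowing principle \cite[theorem 4.1]{Manin}, \cite[theorem 6.7]{BM}.)
Let $(X,A)$ be a simplicial pair with standard simplices, let $f:X\to N$ be a
map, and let $\varphi$ be a morphism from $\Lambda V$ to the forms on $X$ which
agrees with $f^*\phi$ on $A$ and is homotopic to it relative to $A$. Then $f$ is
homotopic relative to $A$ to a $C$--Lipschitz map $f'$, and $f'^*\phi$ is joined
to $\varphi$ by a homotopy whose values on the basis elements are forms on
$X\times I$ bounded by $C$. The constant $C$ depends only on $N$ and its model,
on $\dim X$, on the Lipschitz constant of $f|_A$, and on a bound for $\varphi$ on
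the basis elements.
\end{enumerate}

The homotopy in the next lemma is obtained by the method of \cite[\S8]{BM}.

\begin{lemma}[Self-similar background]
\label{lemmaBackground}
Let $o$ be a rational simplicial $k$--cocycle on $N$ with nonzero cohomology
class. There are $C,\kappa>0$ such that for every integer $R\ge1$ there is a
$C$--Lipschitz map $g:[0,R]^k\to N$ with the following properties:
\begin{enumerate}[(i)]
\item $g$ is simplicial for a triangulation that refines the unit grid;
\item there is a $C$--Lipschitz homotopy $G:[0,R]^k\times I\to N$ from
$x\mapsto r_1(g(x/\lambda))$ to $g$;
\item $\abs{o(g_\#Z)-\kappa s^k}\le Cs^{k-1}$ for every cube $Z\subset[0,R]^k$ of
side $s$ with integer vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Restricting the embedding (S1) to a suitable oriented $k$--plane, we obtain a
morphism $h$ from $H^*(N;\Rset)$ to the constant forms on $\Rset^k$ such that
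$h([o])=\kappa\,\dif x_1\wedge\dots\wedge\dif x_k$ with $\kappa>0$. Let
$\varphi=h\circ\chi$ and $\Delta(x)=x/\lambda$. Since $\chi$ preserves weights,
\[
 \Delta^*\circ\varphi\circ\rho=\varphi .
\]

We triangulate $X=[0,R]^k$ periodically. As $X$ is contractible, (S3) applies to
$\varphi$, to a constant map and to $A=\emptyset$. It gives a $C$--Lipschitz map
$g$ and a bounded homotopy between $g^*\phi$ and $\varphi$. Here and below, the
bounds do not depend on $R$. For $g'=r_1\circ g\circ\Delta$ we then have three
bounded homotopies
\[
 g'^*\phi=\Delta^*g^*r_1^*\phi\simeq\Delta^*g^*\phi\rho
 \simeq\Delta^*\varphi\rho=\varphi\simeq g^*\phi .
\]
Their concatenation is a bounded morphism $\varphi'$ into the forms on
$X\times[0,3]$.

Let $f$ be any Lipschitz homotopy from $g'$ to $g$ on $X\times[0,3]$, and let
$A=X\times\{0,3\}$. The morphisms $f^*\phi$ and $\varphi'$ are homotopic relative
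to $A$, because the obstructions lie in the cohomology of $(X\times[0,3],A)$ in
degrees at least $2$, which vanishes. A second application of (S3) gives (ii).

Next we replace $g$ by a simplicial approximation at a fixed small scale. It is
joined to the former map by a $C$--Lipschitz homotopy. So (i) holds and (ii) is
preserved.

Finally, let $\xi\in\Lambda V$ be a cocycle with $\chi(\xi)=[o]$. Integrating the
bounded homotopies along $I$ shows that $g^*\phi(\xi)-\varphi(\xi)$ has a bounded
primitive. Hence
\[
 \Bigl\lvert\int_Zg^*\phi(\xi)-\kappa s^k\Bigr\rvert\le Cs^{k-1}.
\]
The cocycle $e\mapsto\int_e\phi(\xi)$ differs from $o$ by a fixed coboundary, and
$g_\#\partial Z$ is a sum of at most $Cs^{k-1}$ simplices. This gives (iii).
\end{proof}

\subsection{Construction of the sheets}

\begin{proof}[Proof of theorem~\ref{theoremMain} \eqref{itemScalable}]
Take $p,k,q,v$ and $H$ from proposition~\ref{propositionTopological}, and let
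$w=w(v)$. By propositions~\ref{propositionGrowth}
and~\ref{propositionCriterion}, it is enough to show that $v$ has
$k$--dimensional sheets of weight $w$.

We apply lemma~\ref{lemmaBackground} to $o=v\circ\mathfrak o_H$. We fix a power
$T_0$ of $\lambda$, independent of $R$, so large that
\begin{equation}
\label{eqPositive}
 v\bigl(\mathfrak o_H(g_\#Z)\bigr)\ge1
 \qquad\text{for every cube $Z\subset[0,R]^k$ of the $T_0$--grid.}
\end{equation}
Let $R$ be a power of $\lambda$ and let $T=\lambda^jT_0\le R$.

\step{Step 1. Coarsening the background.}
Set $g_i(x)=r_i(g(x/\lambda^i))$. For $t\in[0,\lambda^i]$, the two homotopies
\[
 F_i\bigl(g(x/\lambda^i),t/\lambda^i\bigr)
 \qquad\text{and}\qquad
 r_{i-1}\bigl(G(x/\lambda^{i-1},t/\lambda^i)\bigr)
\]
are Lipschitz in $(x,t)$, uniformly in $i$ and $R$. Together they lead from $g_i$
to $g_{i-1}$. We concatenate them for $i=j,\dotsc,1$. The total duration is at
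most $4\lambda^j$. After a linear change of time, we obtain a uniformly Lipschitz
homotopy
\[
 \Gamma:[0,R]^k\times[0,T/4]\to N
\]
from $g_j$ to $g_0=g$.

\step{Step 2. Inserting the topological sheet.}
Let $P=[T/4,3T/4]^q$ and let $\iota:P\to I^q$ be the orientation-preserving
homothety between these cubes. For $y\in[0,T]^q$ outside the interior of $P$, and
for every $x\in[0,R]^k$, we set
\[
 f_T(x,y)=\Gamma\bigl(x,\operatorname{dist}_\infty(y,P)\bigr).
\]
For $y\in P$, and for $x$ in the boundary of a cube $B'$ of the $T$--grid, we set
\[
 f_T(x,y)=r_j\bigl(H(g(x/\lambda^j),\iota(y))\bigr).
\]
This makes sense because $g(x/\lambda^j)\in N^{k-1}$ for such $x$. Both formulas
give $g_j(x)$ when $y\in\partial P$. The Lipschitz constant $C\lambda^j$ of $r_j$
is compensated by the factors $\lambda^{-j}$ and $2/T$. So conditions (a) and (b)
of definition~\ref{definitionSheets} hold.

\step{Step 3. Computing the charge.}
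Let $B=B'\times[0,T]^q$ and $Z=B'/\lambda^j$. The first formula is defined for
all $x\in B'$, so $f_T$ has the same class on $\partial B$ as on
$\partial(B'\times P)$. By naturality and additivity of the obstruction cocycle,
this class is $(r_j)_*\mathfrak o_H(g_\#Z)$. By (S2) and \eqref{eqPositive},
\[
 v([f_T|_{\partial B}])=\lambda^{jw}\,v\bigl(\mathfrak o_H(g_\#Z)\bigr)
 \ge(T/T_0)^w .
\]
This is condition (c).
\end{proof}

\begin{remark}
\label{remarkLimits}
Proposition~\ref{propositionTopological} holds for every formal hyperbolic
target. Scalability is only used to thicken the sheet with a bounded Lipschitz
constant. On formal manifolds that are not scalable, self-maps lose powers of a
logarithm \cite{BGM}. The gain $K^\theta$ in \eqref{eqLower} is itself smaller
than $\log R$, so the present argument cannot absorb such losses. We do not know
whether theorem~\ref{theoremMain} holds for every rationally hyperbolic manifold.
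\end{remark}

\end{document}
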